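# Non-unique continuation of classical solutions to the isothermal Euler system

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $k$ we construct $C^k$ data with positive density for the two-dimensional isothermal Euler system whose classical solution implodes at one point and then admits a continuum of entropy continuations. Each continuation has bounded variation and exactly one discontinuity, a closed and uniformly stable shock. Classical data therefore do not determine the future, even among piecewise smooth flows. The proof uses no force, no convex integration and no computer assistance. It joins a non-radial self-similar implosion to a linearly unstable expanding shock.

**Contents.** 1. Introduction. 2. Notation and preliminaries. 3. Main result. 4. A domain with a non-real eigenvalue. 5. The expanding shock. 6. The implosion. 7. Instability and non-uniqueness.

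## 1. Introduction

On the two-dimensional unit torus $Q$, the isothermal Euler system for the density $\rho>0$ and the velocity $u$ reads
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho=0. \tag{1.1}$$
Weak solutions are required to satisfy the entropy inequality
$$\partial_tE+\operatorname{div}((E+\rho)u)\le0,\qquad E=\tfrac12\rho|u|^2+\rho\log\rho. \tag{1.2}$$

By the relative entropy method of Dafermos and DiPerna [Da], a Lipschitz solution is the only entropy solution with its data. Feireisl, Ghoshal and Jana [FGJ] for isentropic flow, and Ghoshal, Jana and Koumatos [GJK] for general systems, replaced the Lipschitz condition by Besov regularity and a one-sided bound that is integrable in time. These results stop at the first compressive singularity. The question behind them is whether the data still determine the solution afterwards.

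Among all entropy solutions they do not. Convex integration [DS] gives non-uniqueness for Riemann data [CDK], for smooth data [CKMS], for a dense set of data [BM], and among Hölder solutions with exponent below $1/7$ [GK]. Those solutions oscillate at all scales. One may hope to exclude them by asking for bounded variation or piecewise smoothness, and in a one-dimensional example strong traces do restore uniqueness [Kr]. Majda's theory [Ma] also propagates a uniformly stable shock uniquely once it is present. On the other hand, computations with singular data suggest that uniqueness can fail without such oscillations [El, BJL].

The question is particularly natural for implosions. Smooth radial implosions were found in [MRRS], and non-radial solutions approaching radial profiles in [CGSS]. Radial continuations past a collapse were constructed in [JT] for (1.1), and in [JLS, CCSV] for other gases.

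In the present article we show that piecewise smoothness does not restore uniqueness, even for vacuum-free data of arbitrarily high finite regularity. In Theorem 3.1 a classical solution of (1.1) becomes singular at a single point of space-time. A continuum of entropy solutions issues from that point, each with one uniformly stable shock. Hence no criterion that tests discontinuities individually and accepts such shocks can select a solution.

Deriving non-uniqueness from an unstable self-similar solution is the idea of Jia and Šverák [JS], and Vishik [Vi] carried it out for the incompressible Euler equations with a force. Unforced incompressible examples with unbounded initial vorticity appeared recently [Ch, HQSZ]. Here the supersonic gas ahead of the shock plays the part of the force. It can be designed to sustain a shock of prescribed shape, and it does not feel perturbations of that shock. The remaining difficulty is to produce this singular inflow from classical data. For that we construct non-radial implosion profiles near those of the radial similarity equation studied in [JT].

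Section 2 collects notation and two linear lemmas. Section 3 states the main result and reduces it to four propositions, which are proved in Sections 4–7.

## 2. Notation and preliminaries

**Definition 2.1.** An *entropy solution* on $[0,T]$ is a pair $(\rho,u)$ with $u$ bounded and $\rho,\rho u,E\in C([0,T];L^1_{loc})$ that satisfies (1.1) and (1.2) in distributions.

On $Q$ such solutions are dissipative in the sense of [GJK].

Consider a front with unit normal $\nu$ and normal speed $S$, moving into a state $(\rho_-,u_-)$. It is a *shock* if $M:=S-u_-\cdot\nu>1$ and the state behind it is
$$\rho_+=M^2\rho_-,\qquad u_+=u_-+(M-M^{-1})\nu. \tag{2.1}$$
These are the Rankine–Hugoniot and Lax conditions, and they imply (1.2) across the front. Majda's condition for uniform stability [Ma] is $M^{-2}(\rho_+/\rho_--1)<1$, so every shock of (1.1) is uniformly stable.

Let $0<\beta<1$. For $t>0$ and $\xi=x/t$, the *similarity flow*
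$$u=\nabla\phi(\xi),\qquad \rho=t^{-\beta}\exp\big(\xi\cdot u-\phi-\tfrac12|u|^2\big) \tag{2.2}$$
solves (1.1) if and only if
$$\Delta\phi-(\xi-\nabla\phi)\cdot\nabla^2\phi\,(\xi-\nabla\phi)=\beta. \tag{2.3}$$
We call a flow *homogeneous* if $u$ and $\rho$ are homogeneous in $(x,t)$ of degrees $0$ and $-\beta$. Every smooth irrotational homogeneous solution has the form (2.2): define $\phi$ by the second formula, and the momentum equation gives the first. For $t<0$ we use the *time reversal* $(\rho,-u)(x,-t)$ of (2.2).

Throughout, $\Omega\ni0$ is a bounded domain with analytic boundary $\Gamma$ of curvature $\kappa>0$. We write $s$ for arclength, $\tau$ for the positive unit tangent, $n=(\cos\theta,\sin\theta)$ for the outer normal and $h(\theta)$ for the support function. We set $\psi_{nn}=n\cdot\nabla^2\psi\,n$, so that
$$\Delta\psi=\psi_{nn}+\psi_{ss}+\kappa\psi_n\quad\text{on }\Gamma. \tag{2.4}$$

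For a small $c_0>0$ let $\Sigma=\{\lambda\in\mathbb C:\operatorname{Re}\lambda\ge c_0(1+|\lambda|)\}$. This set is convex, and closed under addition and conjugation. For $\lambda\in\Sigma$ and functions on $\overline\Omega$ or $\Gamma$, put
$$|f|_j=\|f\|_{C^{j,1/2}}+|\lambda|^{j+1/2}\|f\|_\infty .$$
Interpolation gives $|\lambda||f|_{j-1}+|\nabla f|_{j-1}\le C|f|_j$. Constants never depend on $\lambda\in\Sigma$.

**Lemma 2.2.** Let $j\ge2$. The Dirichlet problem for $\lambda^2-\Delta$ in $\Omega$, and the equation $\lambda^2\zeta-\zeta_{ss}=f$ on $\Gamma$, are uniquely solvable in $C^{j,1/2}$, with
$$|q|_j\le C\big(|\lambda^2q-\Delta q|_{j-2}+\big|q|_\Gamma\big|_j\big),\qquad |\zeta|_j\le C|f|_{j-2}.$$

*Proof.* Solvability holds since $\lambda^2\notin(-\infty,0]$. Following Agmon [Ag], apply the Schauder estimate [ADN] for the elliptic operator $\Delta+e^{2i\arg\lambda}\partial_y^2$ to $q\,e^{i|\lambda|y}$ on $\Omega\times\mathbb R$. This gives the first bound with an extra term $C\|q\|_\infty$, which is absorbed when $|\lambda|$ is large. Compactness covers the other $\lambda$. The same argument applies on $\Gamma$. ∎

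**Lemma 2.3.** Let $Y$ be a smooth vector field on $\overline\Omega$ with $Y\cdot n>0$, and let $B$ be a smooth matrix field. If $\epsilon>0$ is small in terms of $\Omega,c_0,j$ and the $C^{j+1}$ norms of $Y,B$, then
$$(\lambda-\epsilon Y\cdot\nabla+\epsilon B)v=f,\qquad v|_\Gamma=b$$
has a unique continuous solution, and $|v|_j\le C_\epsilon(|\lambda|^{-1}|f|_j+|b|_j)$.

*Proof.* Uniqueness follows by integrating along forward orbits of $Y$. For existence, extend $Y,B,f$ with compact support, and let $\Xi_y$ be the flow of $Y$. The derivatives up to order $j+1$ of $\Xi_y$, and of the fundamental matrix $M_y$ associated with $B$ along it, are $O(e^{Cy})$. Hence
$$v_1=\int_0^\infty e^{-\lambda y}M_{\epsilon y}\,f\circ\Xi_{\epsilon y}\,dy$$
solves the equation, and $|v_1|_j\le C|\lambda|^{-1}|f|_j$.

Add $v_2=e^{-\lambda\mathsf t/\epsilon}M_{\mathsf t}\,(b-v_1)\circ\Xi_{\mathsf t}$, where $\mathsf t$ is the exit time from $\Omega$ and $v_2=0$ where $\mathsf t=\infty$. Split $v_2$ by a partition of unity in $\mathsf t$. By transversality, the piece supported in $|\mathsf t-l|<1$ has norm at most $C_\epsilon e^{-(l-2)_+(c_0/\epsilon-C)}|b-v_1|_j$. These bounds are summable in $l$. ∎

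## 3. Main result

**Theorem 3.1.** Let $k\ge3$ be an integer. There exist $0<T_*<T$, $\beta\in(0,1)$, data $(\rho_0,u_0)\in C^k(Q)$ with $\rho_0>0$, and entropy solutions $(\rho^\alpha,u^\alpha)$, $\alpha\in[0,1]$, of (1.1) on $Q\times[0,T]$ with these data, such that:

1. For $t<T_*$ all of them equal the classical solution, which is of class $C^k$.
2. For $t>T_*$ each has exactly one discontinuity, a closed convex uniformly stable shock of class $C^k$, and is $C^k$ up to the shock from both sides.
3. With $d=|x|+|t-T_*|$, one has $\rho^\alpha\simeq d^{-\beta}$ and $|u^\alpha|\le C$. Off the shock, $|\nabla(\log\rho^\alpha,u^\alpha)|\le C/d$. In particular $(\rho^\alpha,\rho^\alpha u^\alpha)\in L^\infty(0,T;BV(Q))$.
4. Any two of them differ at times arbitrarily close to $T_*$.

Extending the solutions as constants in further variables gives the following.

**Corollary 3.2.** In every space dimension at least two and for every $k$, entropy solutions of (1.1) with vacuum-free $C^k$ data are not unique in $L^\infty(0,T;BV)$.

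**Remark 3.3.** The exponent $\beta$ tends to $1$ as $k\to\infty$, and we do not reach $k=\infty$. We treat only the isothermal law, for which the implosions of Section 6 have arbitrarily large Mach number. We do not claim that the data are generic; compare [CRS].

The proof rests on four propositions.

**Proposition 3.4.** There are domains $\Omega$, arbitrarily close to the unit disc in $C^\infty$, for which
$$\Delta\psi=\mu\psi\ \text{ in }\Omega,\qquad \psi_{nn}=0\ \text{ on }\Gamma \tag{3.1}$$
has a non-zero solution $\psi\in C^{3,1/2}(\overline\Omega)$ with $\mu\notin\mathbb R$.

**Proposition 3.5.** Let $\beta\in(0,1)$ and $i\ge3$. Let $\delta=\|h-1\|_{C^{i+5}}>0$ be small, and let $\epsilon$ be small depending on $\Omega$. There are $r_1\simeq1/\epsilon$ and a homogeneous solution of (1.1), the *reference flow*, on
$$\{t>0\}\cup\{t\le0,\ |x|\ge r_1|t|,\ x\ne0\}.$$
It is smooth except for a shock on $\epsilon t\,\Gamma$, $t>0$. For $t<0$ it is the time reversal of a flow (2.2) whose potential, in polar coordinates, satisfies
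$$\|\phi_\theta\|_{H^i}+r_1\|\phi_r-U_1\|_{H^i}\le C\delta\quad\text{on }r=r_1. \tag{3.2}$$
Here $U_1\in[r_1/3,2r_1/3]$ is a constant, and $C$ does not depend on $\Omega$ or $\epsilon$.

**Proposition 3.6.** For each $K\ge5$ there are $\beta\in(0,1)$ and $\delta_1,r_*>0$ with the following property. Let $r_1\ge r_*$ and $U_1\in[r_1/3,2r_1/3]$. Let smooth Cauchy data on $r=r_1$ be given for which the left side of (3.2), with $i=K+4$, is at most $\delta_1$. Then (2.3) has a solution in $H^{K+1}(B_{r_1})$ that is smooth near $r=r_1$ and takes these data.

**Proposition 3.7.** Let $k\ge3$, and let $\Omega$ be as in both Propositions 3.4 and 3.5. For small $\epsilon$ there are solutions on $\mathbb R^2\times(0,1]$, indexed by $\alpha\in[0,1]$, that equal the reference flow for $|x|\ge2\epsilon t$. With $T_*=0$, they have properties 2 and 4 of Theorem 3.1 and satisfy the pointwise bounds in property 3.

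*Proof of Theorem 3.1.* Take $K=k+2$, and take $\beta,\delta_1,r_*$ from Proposition 3.6. Choose $\Omega$ by Proposition 3.4 so close to the disc that $C\delta\le\delta_1$ in (3.2). Then choose $\epsilon$ so small that Propositions 3.5 and 3.7 apply and $r_1\ge r_*$.

Proposition 3.6 extends $\phi$ to $\mathbb R^2$. The extension is smooth across the non-characteristic circle $r=r_1$, and it lies in $H^{k+3}_{loc}\subset C^{k+1}$. The time reversal of (2.2) is therefore a $C^k$ solution with positive density on $\{t<0\}$. Continue it to $0<t\le1$ by any of the solutions of Proposition 3.7.

The resulting flows are smooth across $t=0$ away from the origin. By homogeneity they satisfy the pointwise bounds in property 3. Equations (1.1) and (1.2) hold away from $(x,t)=0$. Cutting a test function off in a ball of radius $d$ about that point produces an error $O(d^{2-\beta}|\log d|)$, so they hold everywhere. Continuity in time follows by dominated convergence. The $BV$ bound holds because $|x|^{-1-\beta}$ is locally integrable and the shock contributes $O(t^{1-\beta})$.

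To pass to the torus, choose smooth periodic data at $t=0$, with positive density, that agree with our flows on $\frac1{16}\le|x|\le\frac14$. Solve (1.1) classically for $|t|\le T_*$. If $T_*$ is small, finite speed of propagation shows that this solution agrees with our flows on $\frac18\le|x|\le\frac3{16}$. Glue along this annulus and shift time by $T_*$. ∎

## 4. A domain with a non-real eigenvalue

We prove Proposition 3.4 by giving the disc a fine corrugation with no mirror symmetry. Write $z=re^{i\vartheta}$ and, for $n\ge0$,
$$\Psi_n=z^n\sum_{j\ge0}\frac{n!}{j!\,(n+j)!}\Big(\frac{\mu z\bar z}4\Big)^j .$$
Define $\Psi_{-n}$ by exchanging $z$ and $\bar z$. All of these functions solve $\Delta\psi=\mu\psi$.

### 4.1. The disc

Let $\mu=-\omega^2$ with $0<\omega\le2$, and let $|n|\ge2$. Then $\Psi_n$ is a multiple of $J_{|n|}(\omega r)e^{in\vartheta}$. On the unit circle,
$$\partial_r^2\Psi_n=b_n\Psi_n,\qquad b_n=n^2-\omega^2-\Lambda_n,\qquad \Lambda_n=\omega J_{|n|}'(\omega)/J_{|n|}(\omega).$$
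We have $0<\Lambda_n<|n|$. Indeed, for $n\ge2$ the first positive zeros of $J_n,J_n'$ exceed $n$, and $\omega J_n'=nJ_n-\omega J_{n+1}$.

Thus $b_2(0+)=2$ and $b_2(2)<0$. Bessel's equation gives $\omega b_2'=\Lambda_2^2-4-\omega^2<0$. So $b_2$ has a simple zero $\omega_0\in(0,2)$, while $b_n(\omega_0)>0$ for $|n|\ge3$. Put $\mu_0=-\omega_0^2$.

### 4.2. A third-order expansion

For a large integer $N$, let $\Omega$ be the image of the unit disc under $\Phi(w)=we^{g(w)}$, where
$$g=\frac1N\Big(Aw^N+\frac B2w^{2N}\Big),\qquad G=wg'=Aw^N+Bw^{2N}.$$
The outer normal is $w\Phi'/|\Phi'|$, and $w\Phi'=(1+G)z$. If $\Delta\psi=\mu\psi$, then at $z=\Phi(w)$, $|w|=1$,
$$\mathcal B\psi:=|\Phi'|^2\psi_{nn}=(1+G)^2z^2\psi_{zz}+(1+\bar G)^2\bar z^2\psi_{\bar z\bar z}+\tfrac\mu2(1+G)(1+\bar G)z\bar z\,\psi .$$

Let $M_{jl}$ be the coefficient of $w^{2+jN}$ in $\mathcal B\Psi_{2+lN}$. Regard $A,\bar A,B,\bar B$ as independent complex variables with *charges* $1,-1,2,-2$. Then $M_{jl}$ is an entire function of these variables and $\mu$. It has real Taylor coefficients and contains only monomials of charge $j-l$. The following estimates are uniform as $N\to\infty$, when these four variables and $\mu-\mu_0$ lie in the closed unit disc.

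Let $n=2+lN$ with $1\le l\le6$. Since $z^n=O(1)$ and $z\bar z=1+O(1/N)$, the series for $\Psi_n$ gives
$$\mathcal B\Psi_n=\big(n(n-1)+n\mu/4\big)(1+G)^2w^ne^{ng}+O(1).$$
The main term contains only powers $w^p$ with $p\ge n$. For $-6\le l\le-1$ the symmetric statement holds, with powers $p\le n$. Also $\mathcal B\Psi_2=O(1)$.

Let $*$ stand for the indices $1\le|l|\le6$. We have shown that $M_{0*}$ and $M_{*0}$ are $O(1)$. Up to $O(N^{-2})$, the matrix $N^{-2}M_{**}$ consists of two bounded triangular blocks whose diagonal entries tend to $l^2$. Hence
$$d:=M_{00}-M_{0*}M_{**}^{-1}M_{*0}=M_{00}+O(N^{-2}). \tag{4.1}$$
The function $d$ has real coefficients and charge zero. Up to degree three it is therefore
$$d_0(\mu)+d_1(\mu)A\bar A+d_2(\mu)B\bar B+d_+(\mu)A^2\bar B+d_-(\mu)\bar A^2B,$$
and $d_0$ has a simple zero at $\mu_0$.

We claim that $d_+(\mu_0)\ne d_-(\mu_0)$. Write $\Psi_2=f(r)e^{2i\vartheta}$, and let a prime denote $r\partial_r$. Let $P_+,P_-,P_0$ be the radial factors of $z^2\partial_z^2\Psi_2$, $\bar z^2\partial_{\bar z}^2\Psi_2$ and $\frac\mu2r^2\Psi_2$. Then
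$$P_++P_-+P_0=r^2f_{rr},\qquad P_+-P_-=2(f'-f).$$
At $r=1$ and $\mu=\mu_0$ this gives $P_++P_-=-P_0$ and $P_+'=P_-'$.

For each of these factors $P$, on $\Gamma$ we have
$$w^{-2}P(r)e^{2i\vartheta}=P+(\tfrac12P'+P)g+(\tfrac12P'-P)\bar g+O(N^{-2}),$$
with $P$ and $P'$ evaluated at $r=1$ on the right. The only non-zero cubic means over $|w|=1$ that occur are
$$\langle G^2\bar g\rangle=\frac{A^2\bar B}{2N},\qquad\langle G\bar Gg\rangle=\frac{A^2\bar B}N,$$
and their conjugates. By (4.1) and Cauchy's estimates,
$$N(d_+-d_-)(\mu_0)=\tfrac14(P_+'-P_-')-\tfrac12(P_++P_-)+2P_0+O(N^{-1})=\tfrac54\mu_0f(1)+O(N^{-1}).$$
This proves the claim for large $N$. We now fix such an $N$.

Take $A=a$ and $B=ia$, with $a$ real and small. The zero of $d$ near $\mu_0$ is analytic in $a$ and has the form
$$\tilde\mu=\mu_0+\mu_2a^2+i\mu_3a^3+O(a^4),\qquad \mu_2,\mu_3\in\mathbb R,\quad\mu_3\ne0 .$$
At $\mu=\tilde\mu$, let $(c_l)_{|l|\le6}$ be the null vector of $(M_{jl})_{|j|,|l|\le6}$ whose central entry is $1$. Put $\tilde\psi=\sum c_l\Psi_{2+lN}$. The coefficient of $w^{2+jN}$ in $\mathcal B\tilde\psi$ vanishes for $|j|\le6$. By the charge rule it vanishes to order at least $|j|/2$ in $a$ for every $j$. Since $\mathcal B\tilde\psi$ is analytic in $a$, it is $O(a^4)$ in every $C^j$.

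### 4.3. The true eigenvalue

Consider boundary values in $C^{3,1/2}(S^1)$ whose frequencies are $2$ modulo $N$. Let $\mathcal M(\mu,a)$ map such a function to $\mathcal B\psi\in C^{1,1/2}(S^1)$, where $\psi$ solves the Dirichlet problem for $\Delta-\mu$. This is well defined near $(\mu_0,0)$, because $\omega_0$ is below the first zero of $J_0$.

The operator $\mathcal M$ preserves the frequency class. Pulling back by $\Phi$ shows that it is holomorphic in $\mu$ and norm continuous in $a$. At $a=0$ it is the Fourier multiplier $b_n$. By (2.4) it is then a compact perturbation of $-\partial_\vartheta^2$, so it is invertible on the complement of the mode $n=2$.

Its Schur complement $\hat d(\mu,a)$ on that mode equals $b_2$ at $a=0$. By Rouché's theorem, $\hat d$ has one zero $\mu(a)$ near $\mu_0$, and $|\hat d(\mu,a)|\ge c|\mu-\mu(a)|$. The coefficient of $w^2$ in $\tilde\psi$ tends to $f(1)\ne0$, so $\hat d(\tilde\mu,a)=O(a^4)$. Therefore
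$$\operatorname{Im}\mu(a)=\mu_3a^3+O(a^4)\ne0$$
for small $a\ne0$. As $a\to0$ the domain tends to the disc in $C^\infty$. ∎

## 5. The expanding shock

We prove Proposition 3.5. The shock will have constant strength, which allows the flow to be irrotational on both sides.

### 5.1. The flow behind the shock

In the variable $\xi=x/(\epsilon t)$, we seek a function $\varphi$ of zero mean and a constant $m_0$ such that
$$\Delta\varphi-\epsilon^2Y\cdot\nabla^2\varphi\,Y=\beta\ \text{ in }\Omega,\qquad Y\cdot n=m_0\ \text{ on }\Gamma,\qquad Y=\xi-\nabla\varphi. \tag{5.1}$$
For $\epsilon=0$ this is a uniquely solvable Neumann problem, with $m_0=(2-\beta)|\Omega|/|\Gamma|$. The implicit function theorem gives a solution for small $\epsilon$, converging in every $C^j$ as $\epsilon\to0$. Smooth solutions of analytic elliptic equations with analytic Neumann data are analytic up to an analytic boundary [Mo, §6.7], so $\varphi$ is analytic on $\overline\Omega$.

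By (2.2) and (2.3),
$$u=\bar u:=\epsilon\nabla\varphi,\qquad\rho=t^{-\beta}e^{\bar q},\qquad\bar q=\epsilon^2\big(\xi\cdot\nabla\varphi-\varphi-\tfrac12|\nabla\varphi|^2\big)$$
solves (1.1) in $\epsilon t\,\Omega$. The front $\epsilon t\,\Gamma$ has speed $S=\epsilon h$, so $S-\bar u\cdot n=m:=\epsilon m_0$. By (2.1) it is a shock with $M=1/m$ if the state ahead of it is
$$\rho_-=m^2t^{-\beta}e^{\bar q},\qquad u_-=\bar u-(m^{-1}-m)n. \tag{5.2}$$

Both $\log\rho$ and $|u-x/t|^2$ jump by constants, and the tangential velocity is continuous. Hence (5.2) arises from Cauchy data for (2.3) in which $\phi$ jumps by a constant. These data are analytic and non-characteristic. The Cauchy–Kovalevskaya theorem gives an analytic irrotational flow with trace (5.2) in a two-sided conical neighbourhood of the front.

### 5.2. The flow ahead of the shock

Put $\tilde h=h-1$ for $t>0$ and $\tilde h=0$ for $t\le0$. We use the coordinates
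$$x=\varrho\,n(\theta)+\epsilon t(\tilde hn+\tilde h'\tau),\qquad z=t/\varrho .$$
They are polar coordinates for $t\le0$, and the front is $z=1/\epsilon$. Write $u=u_1n+u_2\tau$ and $\log\rho=\ell-\beta\log\varrho$, with $u_1,u_2,\ell$ functions of $(z,\theta)$. Set
$$J=1+\epsilon z(\tilde h+\tilde h''),\qquad\omega=\frac{u_2-\epsilon\tilde h'}J,\qquad\mathsf D=\big(1-z(u_1-\epsilon\tilde h)\big)\partial_z+\omega\partial_\theta .$$
Then (1.1) becomes
$$\begin{aligned}\mathsf Du_1-z\partial_z\ell&=\beta+\omega u_2,\\ \mathsf Du_2+J^{-1}\partial_\theta\ell&=-\omega u_1,\\ \mathsf D\ell-z\partial_zu_1+J^{-1}\partial_\theta u_2&=\beta(u_1-\epsilon\tilde h)-J^{-1}u_1 .\end{aligned} \tag{5.3}$$

We solve (5.3) from $z=1/\epsilon$ down to $z=-m/2$. Define $y$ by $m+z=(m+1/\epsilon)e^{-y}$. On this range $0\le y\le C|\log\epsilon|$ and $|z/(m+z)|\le1$. Moreover $J-1=O(\delta e^{-y})$ in $C^{i+3}_\theta$.

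Multiply (5.3) by $-m$. For $X=(u_1+1/m,u_2,\ell)$ we obtain
$$(I+\epsilon A_0)\partial_yX+\epsilon A_1\partial_\theta X=\big(0,\,-u_2/J,\,\beta-1/J\big)+\epsilon R. \tag{5.4}$$
The matrices $A_0,A_1$ are symmetric, and $A_0,A_1,R$ depend only on $(y,\theta,X_1,X_2)$. For $|X_1|,|X_2|\le1$ they are bounded with all derivatives on each side of $z=0$, uniformly in $\epsilon$. At $y=0$, (5.2) gives $X_1=\epsilon h$, $X_2=O(\epsilon)$ and $\ell=\text{const}+O(\epsilon^2)$.

Let $\ell^0$ be this constant plus $\int_0^y(\beta-1/J)\,dy$, and put $\tilde X=X-(0,0,\ell^0)$. The term $-u_2/J$ has the dissipative sign, and its commutators with $\partial_\theta$ are $O(e^{-y})$. In the $H^j_\theta$ norm defined by $I+\epsilon A_0$, the energy estimate is therefore
$$\tfrac d{dy}\|\tilde X\|\le C(\epsilon+e^{-y})\|\tilde X\|+C\epsilon\qquad\text{while }\|\tilde X\|\le1.$$
So a smooth solution exists on the whole range, and $\tilde X=O(\epsilon|\log\epsilon|)$ in any fixed $H^j$.

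This solution agrees with the analytic one near the front. It is smooth across the non-characteristic surface $t=0$. It is irrotational, because $\rho^{-1}\operatorname{curl}u$ is transported and every particle path meets the front.

Write this flow as $\log\rho=-\beta\log t+q_-(\xi)$, $u=u_-(\xi)$ for $t>0$. On $\Gamma$ the normal derivative in $\xi$ is $\varrho\partial_\varrho$. Hence (5.4) at $y=0$ gives, in every $C^j(\Gamma)$,
$$\partial_nq_-=-\kappa+O(\epsilon),\qquad\partial_nu_-=O(\epsilon). \tag{5.5}$$

It remains to prove (3.2). Inserting $\partial_y\ell=\beta-1/J+O(\epsilon)$ in the first equation gives
$$\partial_yu_1=-m\beta+\frac{mz}{m+z}\Big(\beta-\frac1J\Big)+O(\epsilon^2).$$
Once $\epsilon$ is small in terms of $\Omega$, it follows that $\|\partial_\theta u_1\|_{H^i}\le C\epsilon\delta$ and $\|\partial_\theta\ell\|_{H^i}\le C\delta$, with $C$ independent of $\Omega$.

Put $r_1=2/m$. On $r=r_1$ the reversed potential has $\phi_r=-u_1=r_1/2+o(1)$. Let $U_1$ be the mean of $\phi_r$ there. By (2.2),
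$$\phi_\theta=-\partial_\theta\ell+(r_1-\phi_r)\partial_\theta\phi_r-u_2\partial_\theta u_2,$$
and (3.2) follows. ∎

## 6. The implosion

We prove Proposition 3.6. Equation (2.3) is elliptic near the origin and hyperbolic far from it. We solve it inwards, with estimates that are uniform in $r_1$.

### 6.1. Radial profiles

Let $\sigma=1-\beta$ be small and put $r_0=1/\sigma$. For a radial solution $\bar\phi$ write $U=\bar\phi_r$ and $w=r-U$. Then (2.3) reads
$$U'=1-w'=\frac{\sigma-w/r}{w^2-1}. \tag{6.1}$$
Let $w_0(r)$ be the positive root of $w^2+w/r=1+\sigma$. It is increasing, and its graph meets the line $w=\sigma r$ only at $(r_0,1)$. Let $\mathcal W$ be the closed region between the two.

Solutions have slope $1$ on the line and slope $0$ on the graph. Hence a solution in $\mathcal W$ stays there as $r$ moves towards $r_0$, from either side. In $\mathcal W$ we have $0\le U'\le1$. The odd analytic solution at the regular singular point $r=0$ has $w\sim\frac{1+\sigma}2r$, so it starts in $\mathcal W$.

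Graphs of solutions are orbits of $\dot r=w^2-1$, $\dot w=w^2-1-\sigma+w/r$. At $(r_0,1)$ the eigenvalues solve $\Lambda^2-(2+\sigma)\Lambda+2\sigma^2=0$, so $\Lambda_-\sim\sigma^2$ and $\Lambda_+\sim2$. The eigendirections have slopes $\Lambda_\pm/2$. Orbits in $\mathcal W$ are therefore tangent to the slow direction.

Fix $\sigma$ so small that $\Lambda_-<1/(K+10)$ and $\Lambda_+>1$, with $\Lambda_+/\Lambda_-$ not an integer. By Poincaré's theorem, a non-resonant analytic node can be linearised analytically. In linearising coordinates these orbits are $y_+=c|y_-|^{\Lambda_+/\Lambda_-}$.

Consequently each value $w(2r_0)\in[w_0(2r_0),2]$ determines a radial solution $\bar\phi\in C^{K+10}(\overline B_{2r_0})$, analytic off $r=r_0$, with $w'(r_0)=\Lambda_-/2$. We call these solutions *radial profiles*.

### 6.2. Crossing the sonic line

**Lemma 6.1.** There is $\delta_2>0$ with the following property. Suppose smooth Cauchy data $(\phi_r,\phi_\theta)$ on $r=2r_0$ lie within $\delta_2$, in $H^{K+2}$, of those of a radial profile. Then (2.3) has a solution in $H^{K+1}(B_{2r_0})$ with these data, smooth near $r=2r_0$.

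*Proof.* The Cauchy data of the profiles form a compact set, so it suffices to treat one profile $\bar\phi$. The linearised operator is
$$L=(1-w^2)\partial_r^2+(2wU'+r^{-1})\partial_r+r^{-2}\partial_\theta^2 .$$
We use the multiplier method for equations of mixed type [Fr, Gu] in $B=B_{r_0+3\eta}$, with $\eta$ small. Write $\|\cdot\|_j$ for the $H^j(B)$ norm.

*Step 1: a coercive form.* For $j=K,K+1$ we construct a bilinear form $\mathfrak B_j$ with
$$\mathfrak B_j(L\psi,\psi)\ge c\|\psi\|_{j+1}^2,\qquad\psi\in H_0^{j+2}(B). \tag{6.2}$$
Here $\mathfrak B_j(f,\psi)$ is a finite sum of terms $\int(Pf)(\mathsf MP\psi)$, where $P$ and $\mathsf M$ are smooth real differential operators of orders at most $j$ and $1$.

For a weight $b(r)$, integration by parts gives
$$\iint r^2b\,\psi_rL\psi\,dr\,d\theta=\iint r^2\Big[bw(1+U')+\frac{bw^2}r+\frac{b'}2(w^2-1)\Big]\psi_r^2+\frac{b'}2\psi_\theta^2\,dr\,d\theta. \tag{6.3}$$
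Take $b=e^{\sigma r^2/4}$. Since $w\ge\sigma r/2$, the right side is at least $c\int r^2|\nabla\psi|^2\ge c\|\psi\|_0^2$.

Next let $P_l=\partial_r^l\partial_\theta^{j-l}$. Up to terms of order $j$,
$$P_lL=LP_l-2lww'\partial_rP_l-2lr^{-3}\partial_\theta P_{l-1}.$$
Apply (6.3) to $P_l\psi$, with $b=r$ for $r\ge r_0-\eta$ and $b=0$ near the origin. Since $2lw'(r_0)<1$, the coefficients of $(\partial_rP_l\psi)^2$ and $(\partial_\theta P_l\psi)^2$ are positive for $r\ge r_0-\eta$. The term containing $P_{l-1}$ is absorbed by summing over $l$ with rapidly decreasing weights. This controls $\nabla^{j+1}\psi$ on $r\ge r_0-\eta$, up to $C\|\psi\|_j^2+C\|\psi\|^2_{H^{j+1}(B_{r_0-\eta})}$.

The operator $L$ is elliptic for $r<r_0$. Let $\chi_0\in C_c^\infty(B_{r_0})$ equal $1$ on $B_{r_0-\eta}$. Then $-\sum_{|\gamma|=j}\int\chi_0^2\,\partial^\gamma\psi\,\partial^\gamma L\psi$ controls the last error, up to $C\|\psi\|_j^2$. Add a large multiple of this form, interpolate, and add a larger multiple of the first form. This gives (6.2).

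*Step 2: solvability of $L$.* Let $f=f_l(r)e^{il\theta}\in C_c^\infty(B)$. For $r>r_0$, solve the ordinary differential equation for $\psi_l$ with zero data on $\partial B$. For $r<r_0$, take a solution that is smooth at the origin.

With $y=r-r_0$, the equation has the form
$$y\psi_l''=p\,\psi_l'+p_1\psi_l+p_2 .$$
Its coefficients are $C^{K+5}$ across $y=0$, and $p(0)\ge1/\Lambda_->K+10$. Integrating towards $y=0$ shows that $\psi_l$ and $\psi_l'$ are bounded.

We use the following fact. If $yv'=pv+F$ with $p,F\in C^j$ and $p(0)>j$, then $v$ is $C^j$ up to $0$ on either side, and its Taylor polynomial is determined by those of $p$ and $F$. Indeed, subtract the formal Taylor polynomial. Variation of constants shows that the remainder is $o(|y|^j)$, and the equation then bounds its derivatives.

By induction, $\psi_l$ is $C^{K+5}$ up to $r_0$ from each side, with derivatives there determined by $\psi_l(r_0)$. By the maximum principle, the regular homogeneous solution on $(0,r_0)$ can be taken positive and non-decreasing. Adding a multiple of it makes the two values at $r_0$ agree. We obtain $\psi\in C_c^{K+5}(B)$ with $L\psi=f$. By density and (6.2), $L$ has a bounded right inverse $L^{-1}:H_0^{K+1}(B)\to H_0^{K+2}(B)$.

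*Step 3: the nonlinear equation.* On $r_0+\eta\le r\le2r_0$ the equation is strictly hyperbolic. So the Cauchy problem has a smooth solution there, within $C\delta_2$ of $\bar\phi$ in $H^{K+3}$ after adding a constant. Cut off the difference to get a function $\phi_a$ that equals this solution for $r\ge r_0+2\eta$ and equals $\bar\phi$ for $r\le r_0+\eta$.

For $\phi=\phi_a+\psi$, equation (2.3) becomes
$$L\psi+\mathcal Q(\psi)=f,\qquad\mathcal Q(\psi)=a^{il}\partial_{il}\psi+b^i\partial_i\psi .$$
Here $\|f\|_{K+1}\le C\delta_2$ and $f=0$ for $r\ge r_0+2\eta$. The coefficients are polynomials in $\nabla\psi$, with $\|(a,b)\|_K\le C(\delta_2+\|\psi\|_{K+1})$ for small $\psi$.

Let $\chi\in C_c^\infty(B)$ equal $1$ for $r\le r_0+2\eta$, and let $\mathcal J$ be an even mollifier with small support. We claim that, uniformly in $\mathcal J$,
$$\big|\mathfrak B_K\big(\mathcal J\chi\mathcal Q(\mathcal J\psi),\psi\big)\big|\le C(\delta_2+\|\psi\|_{K+1})\|\psi\|_{K+1}^2. \tag{6.4}$$
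The commutator $[\mathcal J,P^*\mathsf MP]$ is uniformly of order $2K$. So moving $\mathcal J$ to the second argument costs $C\|\chi\mathcal Q\|_{K-1}\|\psi\|_{K+1}$. Moser's inequalities bound the commutators with $P$. The remaining terms $\int\chi a^{il}\partial_{il}v\,\mathsf Mv$, with $v=P\mathcal J\psi$, are bounded by $C\|a\|_{C^1}\|\psi\|_{K+1}^2$ after integration by parts. This proves (6.4).

Consider the compact fixed point problems
$$\psi=\vartheta L^{-1}\big(f-\mathcal J\chi\mathcal Q(\mathcal J\psi)\big),\qquad0\le\vartheta\le1,$$
in $H_0^{K+1}(B)$. By (6.2) and (6.4), none has a solution with $\|\psi\|_{K+1}=C_1\delta_2$, if $C_1$ is large and then $\delta_2$ small. The Leray–Schauder theorem gives a solution in this ball for $\vartheta=1$.

Letting $\mathcal J\to I$, we find $\psi\in H_0^{K+1}(B)$ with $L\psi+\chi\mathcal Q(\psi)=f$. For $r\ge r_0+2\eta$ this is a homogeneous hyperbolic equation with zero Cauchy data. Hence $\psi=0$ there, and $\chi$ may be omitted. ∎

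### 6.3. The supersonic region

*Proof of Proposition 3.6.* Solve (6.1) inwards from $U(r_1)=U_1$. While $2\le w\le r$ we have $|U'|\le(w^2-1)^{-1}\le\frac13$, so $w'\ge\frac23$ and $U$ changes by $O(1)$. Hence $w$ reaches $2$ at some $r_2\ge r_1/4$. For large $r_1$ the point $(r_2,2)$ lies in $\mathcal W$, so the solution continues as a radial profile. On $[2r_0,r_1]$ we have
$$1<w_0(2r_0)\le w\le r,\qquad-\tfrac13\le U'\le1 .$$

Put $\psi=\phi-\bar\phi$, $a=\psi_r$ and $c=\psi_\theta/r$. Equation (2.3) becomes
$$\mathsf A\psi_{rr}-2\mathsf B\psi_{r\theta}-\psi_{\theta\theta}=\mathsf G\psi_r+\mathsf H\psi_\theta, \tag{6.5}$$
where
$$\mathsf A=\frac{r^2((w-a)^2-1)}{1-c^2},\qquad\mathsf B=\frac{r(w-a)c}{1-c^2},$$
$$\mathsf G=\frac{r^2(2w-a)U'+r}{1-c^2},\qquad\mathsf H=-\frac{(r+w-a)c}{1-c^2}.$$
All norms below are taken in $\theta$, and constants do not depend on $r_1$.

Suppose that $\mathsf n=w\|a\|_{C^1}+\|c\|_{C^1}$ is small. Then (6.5) is strictly hyperbolic, and
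$$E_j^2:=\sum_{l\le j}\int\mathsf A(\partial_\theta^la)^2+(\partial_\theta^{l+1}\psi)^2\,d\theta\simeq r^2\big(w^2\|a\|_{H^j}^2+\|c\|_{H^j}^2\big).$$
The equation gives $\|\psi_{rr}\|_\infty\le C\mathsf n/w^2$ and $\|\psi_{rr}\|_{H^{j-1}}\le CE_j/(rw^2)$.

Apply $\partial_\theta^l$ to (6.5), multiply by $\partial_\theta^la$ and integrate. The coefficient of $(\partial_\theta^la)^2$ on the right is
$$\mathsf G+\tfrac12\partial_r\mathsf A-\partial_\theta\mathsf B\ge r^2w(1+U'-C\mathsf n)\ge\tfrac12r^2w .$$
By Moser's inequalities, the commutators and $\partial_\theta^l(\mathsf H\psi_\theta)$ have $L^2$ norm at most $Cr\mathsf nE_j$. Therefore
$$\tfrac d{dr}E_j^2\ge r^2w\|a\|_{H^j}^2-Cr\mathsf nE_j\|a\|_{H^j}\ge-C\frac{\mathsf n^2}wE_j^2. \tag{6.6}$$

On $[r_2,r_1]$, assume as a bootstrap hypothesis that $\|a\|_{C^1}+\|c\|_{C^1}\le\delta'/r_1$, for a small fixed $\delta'$. Then $\mathsf n\le\delta'w/r_1$, so $\int\mathsf n^2w^{-1}dr\le C$. With $i=K+4$, (6.6) gives $E_i\le CE_i(r_1)\le C\delta_1r_1$, that is,
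$$w\|a\|_{H^i}+\|c\|_{H^i}\le C\delta_1 .$$
Now use (6.5), the bound $|U'|\le Cw^{-2}$, and the bootstrap hypothesis in the quadratic terms. They give
$$\|a_r\|_{H^{i-1}}\le Cw^{-2}\big(\|a\|_{H^{i-1}}+\delta_1/r_1\big).$$
Since $\int w^{-2}dr\le C$, we obtain $\|a\|_{H^{i-1}}\le C\delta_1/r_1$. Integrating once more gives $\|\psi_\theta\|_{H^{i-2}}\le C\delta_1$. For small $\delta_1$ this closes the bootstrap, and $E_{i-2}(r_2)\le C\delta_1$.

On $[2r_0,r_2]$ we use $\mathsf n\le CE_{i-2}/r$. Since $r^{-2}$ is integrable, (6.6) shows that the solution reaches $r=2r_0$ with $E_{i-2}\le C\delta_1$. Lemma 6.1 completes the proof. ∎

## 7. Instability and non-uniqueness

We prove Proposition 3.7. Let $\lambda_0$ be the square root, with positive real part, of the non-real eigenvalue of (3.1). Fix $\Sigma$ with $\lambda_0$ in its interior. The non-circular shape is the source of the instability; the classical circular stagnation shock is stable [Ve].

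### 7.1. The perturbation equations

Let $\xi=x/(\epsilon t)$, and take $Y,\bar u,\bar q,m$ from Section 5.1. Put
$$\mathcal T=\epsilon t\partial_t,\qquad D=\mathcal T-\epsilon Y\cdot\nabla,\qquad H=\nabla^2\varphi=I-\nabla Y,$$
where $\partial_t$ is taken at fixed $\xi$. We leave the flow ahead of the shock unchanged. Behind it, we let the point $\epsilon t(\xi+\eta(t,\xi))$, $\xi\in\overline\Omega$, carry the values
$$\log\rho=-\beta\log t+\bar q(\xi)+\tilde q,\qquad u=\bar u(\xi)+\tilde v .$$
If $(D+\epsilon)\eta=\tilde v$, then $D$ is $\epsilon t$ times the material derivative, and (1.1) reads
$$Du+\sum_i(Du_i)\nabla\eta_i+\nabla(\bar q+\tilde q)=0,\qquad D(\bar q+\tilde q)+\operatorname{tr}\big[\nabla u\,(I+\nabla\eta)^{-1}\big]=\epsilon\beta. \tag{7.1}$$

On $\Gamma$ we take $\eta=\zeta n$. The front then has unit normal $\nu$ parallel to $(1+\kappa\zeta)n-\zeta_s\tau$, and speed $S=\nu\cdot(\epsilon\xi+(\mathcal T+\epsilon)\zeta\,n)$. We impose (2.1), with $(q_-,u_-)$ evaluated at $\xi+\zeta n$.

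Following Alinhac [Al], introduce $q=\tilde q-\eta\cdot\nabla\bar q$ and $v=\tilde v-\epsilon H\eta$. Then $\eta$ is the linear function of $(v,\zeta)$ defined by
$$(D+\epsilon-\epsilon H)\eta=v,\qquad\eta|_\Gamma=\zeta n. \tag{7.2}$$
Since the background solves (1.1), $\eta$ drops out of the linear part of (7.1). We obtain
$$Dv+\epsilon Hv+\nabla q=F,\qquad Dq+\operatorname{div}v+v\cdot\nabla\bar q=f,\qquad(q,v)|_\Gamma-\mathcal H\zeta=b. \tag{7.3}$$
Here $F=-\sum_i(D\tilde v_i)\nabla\eta_i$. The terms $f$ and $b$ are analytic functions of $(\nabla\tilde v,\nabla\eta)$ and $(\zeta,\zeta_s,\mathcal T\zeta)$ respectively, and vanish to second order at $0$.

The linear variation of $M$ is $\dot M=(\mathcal T+\epsilon)\zeta-\epsilon(Y\cdot\tau)\zeta_s-\zeta\,n\cdot\partial_nu_-$. By (2.1),
$$\mathcal H\zeta=\Big(\zeta\partial_n(q_--\bar q)+2m\dot M,\ \ \zeta\partial_n(u_--\bar u)+(1+m^2)\dot Mn-(m^{-1}-m)\zeta_s\tau\Big).$$
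In view of (5.5), the relation $(q,v)=\mathcal H\zeta$ says that
$$q=-\kappa\zeta+O(\epsilon),\qquad v\cdot n=\mathcal T\zeta+O(\epsilon),\qquad m\,v\cdot\tau=-\zeta_s+O(\epsilon). \tag{7.4}$$
Each error is a linear combination of $\zeta,\zeta_s,\mathcal T\zeta$ with coefficients $O(\epsilon)$ in every $C^j(\Gamma)$.

### 7.2. The linear problem

Replace $\mathcal T$ by $\lambda\in\Sigma$. Let $\mathcal L(\lambda)$ be the operator $(q,v,\zeta)\mapsto(F,f,b)$ defined by (7.3). Its domain has the norm $|q|_k+|v|_k+|\zeta|_{k+1}$. Its target has the norm
$$\mathsf N=|F|_{k-1}+|f|_{k-1}+|b|_k+\inf\{|\chi|_{k-1}+|\chi'|_{k-1}:\operatorname{curl}F=D\chi+\chi'\}.$$
Up to equivalence of norms, neither space depends on $\lambda$. The operator is bounded and continuous in $\lambda$, because
$$\operatorname{curl}(Dv+\epsilon Hv)=(D+\epsilon-\epsilon\operatorname{div}Y)\operatorname{curl}v. \tag{7.5}$$

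**Lemma 7.1.** For each small $\epsilon$, the operator $\mathcal L(\lambda)$ is Fredholm of index zero on $\Sigma$. For large $|\lambda|$ it is invertible, with uniformly bounded inverse.

*Proof.* Suppose that the first and third equations in (7.3) hold, and put $\mathsf e=Dq+\operatorname{div}v+v\cdot\nabla\bar q-f$. By Lemma 2.3, $\mathsf e=0$ if and only if $D\mathsf e=0$ and $\mathsf e|_\Gamma=0$. The first equation gives
$$D\mathsf e=D^2q-\Delta q+\mathcal K(q,v)+\operatorname{div}F+F\cdot\nabla\bar q-Df,$$
where $\mathcal K$ is a first-order operator independent of $\lambda$.

On $\Gamma$ we have $D=T-m\partial_n$, with $T=\lambda-\epsilon(Y\cdot\tau)\partial_s$. Hence
$$m\,\partial_nv=Tv+\epsilon Hv+\nabla q-F, \tag{7.6}$$
$$m\,\mathsf e=(1-m^2)q_n+n\cdot(Tv+\epsilon Hv-F)+m\big(Tq+\tau\cdot v_s+v\cdot\nabla\bar q-f\big).$$
In the last expression, replace the traces of $q$ and $v$ by $\mathcal H\zeta+b$.

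The conditions $D\mathsf e=0$ and $m\mathsf e|_\Gamma=0$, with the boundary condition for $q$, form a system for $(q,\zeta)$. By (7.4), its principal part differs from
$$(q,\zeta)\mapsto\big(\lambda^2q-\Delta q,\ \ q|_\Gamma,\ \ q_n+\lambda^2\zeta-\zeta_{ss}\big)$$
by an operator of norm $O(\epsilon)$, uniformly on $\Sigma$. Here the three components are measured in $|\cdot|_{k-2}$, $|\cdot|_k$ and $|\cdot|_{k-1}$. The displayed operator is triangular, and by Lemma 2.2 it is uniformly invertible. Fix $\epsilon$ so small that the principal part is invertible too. From now on constants may depend on $\epsilon$. We get
$$|q|_k+|\zeta|_{k+1}\le C\big(\mathsf N+|q|_{k-1}+|v|_{k-1}+|\zeta|_k\big). \tag{7.7}$$

Let $\mathsf N'=\mathsf N+|q|_k+|\zeta|_{k+1}$. Lemma 2.3 determines $v\in C^{k-1,1/2}$ from $(q,\zeta)$ and the data, with $|\lambda||v|_{k-1}\le C\mathsf N'$. The lower-order terms in (7.7) are thus $O(\mathsf N'/|\lambda|)$. For large $|\lambda|$, a Neumann series gives a unique solution of (7.3), with $\mathsf N'\le C\mathsf N$.

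We next recover one more derivative of $v$, for any $\lambda\in\Sigma$. The second equation gives $|\operatorname{div}v|_{k-1}\le C\mathsf N'$. By (7.6), the trace of $\operatorname{curl}v$ obeys the same bound. By (7.5) and Lemma 2.3 applied to $\operatorname{curl}v-\chi$, so does $\operatorname{curl}v$ in $\Omega$. Hence $|\lambda^2v-\Delta v|_{k-2}\le C\mathsf N'$, and Lemma 2.2 gives $|v|_k\le C\mathsf N'$.

This proves the assertion for large $|\lambda|$. For every $\lambda\in\Sigma$ we also have an a priori estimate modulo compact terms, so $\mathcal L(\lambda)$ is semi-Fredholm. Its index is constant on the connected set $\Sigma$, and is therefore zero. ∎

**Lemma 7.2.** For each small $\epsilon$ there is $\lambda\in\Sigma$ at which $\mathcal L(\lambda)$ is not invertible.

*Proof.* We work with the adjoint problem, which has no boundary layer as $\epsilon\to0$. By (5.1), $\operatorname{div}(e^{\bar q}Y)=(2-\beta)e^{\bar q}$. Put $D^*=\lambda+\epsilon Y\cdot\nabla+\epsilon(2-\beta)$, and suppose that
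$$D^*V+\epsilon HV=\nabla P,\qquad D^*P=\operatorname{div}V+V\cdot\nabla\bar q. \tag{7.8}$$
For any solution of (7.3), integration by parts gives
$$\int_\Omega e^{\bar q}(Pf+V\cdot F)=\int_\Gamma e^{\bar q}\big[q(V\cdot n-mP)+(v\cdot n)(P-mV\cdot n)-m(v\cdot\tau)(V\cdot\tau)\big].$$
Let $b=0$, insert (7.4), and integrate by parts along $\Gamma$. The right side then vanishes for all $\zeta$ provided that
$$\lambda P-\kappa V\cdot n-\partial_s(V\cdot\tau)+\epsilon\mathcal K_1(P,V)=0\quad\text{on }\Gamma. \tag{7.9}$$
Here $\mathcal K_1$ is a first-order tangential operator, holomorphic and uniformly bounded for $\lambda$ near $\lambda_0$. A non-zero solution of (7.8) and (7.9) therefore shows that $\mathcal L(\lambda)$ is not onto.

The backward flow of $Y$ preserves $\overline\Omega$. Integration along it defines $(D^*)^{-1}$, which is uniformly bounded on $C^{1,1/2}$. Also
$$\operatorname{curl}(D^*V+\epsilon HV)=D^*\operatorname{curl}V+\epsilon\mathcal K_2V,$$
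with $\mathcal K_2$ of first order and uniformly bounded. Let $\Delta_0$ be the Dirichlet Laplacian. Given $\psi\in C^{3,1/2}(\overline\Omega)$, solve
$$V=\nabla\psi-\epsilon\nabla^\perp\Delta_0^{-1}(D^*)^{-1}\mathcal K_2V$$
in $C^{2,1/2}$ by a Neumann series. Then $D^*V+\epsilon HV$ is a gradient $\nabla P$, and we normalise $P-\lambda\psi$ to have zero mean. We have
$$\|V-\nabla\psi\|_{C^{2,1/2}}+\|P-\lambda\psi\|_{C^{2,1/2}}\le C\epsilon\|\psi\|_{C^{3,1/2}} .$$

The two remaining equations now read $\mathcal A_\epsilon(\lambda)\psi=0$. The family $\mathcal A_\epsilon$ is holomorphic near $\lambda_0$ and differs by $O(\epsilon)$ in norm from
$$\mathcal A_0(\lambda)\psi=\big(\lambda^2\psi-\Delta\psi,\ \lambda^2\psi-\psi_{ss}-\kappa\psi_n\big)\in C^{1,1/2}(\overline\Omega)\times C^{1,1/2}(\Gamma).$$
Without the compact term $\kappa\psi_n$, this operator is invertible by Lemma 2.2. So $\mathcal A_0$ is Fredholm of index zero, and it is invertible for large $|\lambda|$. By (2.4) and (3.1), $\mathcal A_0(\lambda_0)$ has a kernel. By the analytic Fredholm theorem, $\mathcal A_0$ is invertible on a small circle around $\lambda_0$.

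For small $\epsilon$, $\mathcal A_\epsilon^{-1}$ is uniformly bounded on that circle. If it existed throughout the enclosed disc, the maximum principle would give the same bound at $\lambda_0$. A Neumann series would then invert $\mathcal A_0(\lambda_0)$, which is impossible. So $\mathcal A_\epsilon(\lambda)$ fails to be invertible for some $\lambda$ in the disc. Having index zero, it has a kernel, and the corresponding $(P,V)$ is non-zero. ∎

### 7.3. The nonlinear solutions

*Proof of Proposition 3.7.* We construct an unstable manifold as a convergent power series, as in the parameterisation method [CFL].

By Lemmas 7.1 and 7.2, the points of $\Sigma$ at which $\mathcal L$ has a kernel form a non-empty compact set. Choose $\lambda$ in it with maximal real part. Let $U_*\ne0$ lie in the kernel, and take $U_*$ real if $\lambda$ is real.

For $I=(i_1,i_2)\in\mathbb N_0^2$ put $\lambda_I=i_1\lambda+i_2\bar\lambda$. If $|I|\ge2$, then $\lambda_I\in\Sigma$, $|\lambda_I|\simeq|I|$ and $\operatorname{Re}\lambda_I>\operatorname{Re}\lambda$. Thus the operators $\mathcal L(\lambda_I)$, $|I|\ge2$, have uniformly bounded inverses.

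Let $\mathscr A^j$ be the space of series $g=\sum g_IZ_1^{i_1}Z_2^{i_2}$, with coefficients on $\overline\Omega$ or $\Gamma$, for which
$$\|g\|=\sum_I\big(\|g_I\|_{C^{j,1/2}}+|I|^{j+1/2}\|g_I\|_\infty\big)<\infty .$$
Multiplication is bounded on $\mathscr A^j$, so analytic functions act on small elements through their power series. Let $\mathcal T$ multiply $g_I$ by $\lambda_I$. Then $\mathcal T$ and $\nabla$ are bounded derivations from $\mathscr A^j$ to $\mathscr A^{j-1}$.

Consider $U=(q,v,\zeta)\in\mathscr A^k\times\mathscr A^k\times\mathscr A^{k+1}$ with no constant term. By Lemma 2.3, (7.2) defines $\eta\in\mathscr A^k$ as a bounded linear function of $U$. For small $U$, the nonlinear terms $\mathcal N(U)=(F,f,b)$ lie in $\mathscr A^{k-1}\times\mathscr A^{k-1}\times\mathscr A^k$ and contain only indices $|I|\ge2$. Moreover,
$$\operatorname{curl}F=-\sum_i\det(\nabla D\tilde v_i,\nabla\eta_i)=D\chi+\chi',\qquad\chi=-\sum_i\det(\nabla\tilde v_i,\nabla\eta_i).$$
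The remainder $\chi'$ is quadratic in $(\nabla\tilde v,\nabla\eta)$, because $[D,\nabla]$ is of first order and $D\eta=\tilde v-\epsilon\eta$. Hence $\chi,\chi'\in\mathscr A^{k-1}$, and no derivative is lost.

Let $\mathcal S$ apply $\mathcal L(\lambda_I)^{-1}$ to the coefficient of index $I$. For small $U,U'$ we have shown that
$$\|\mathcal S\mathcal N(U)-\mathcal S\mathcal N(U')\|\le C(\|U\|+\|U'\|)\|U-U'\| .$$
For small $a>0$ the equation
$$U=a(Z_1U_*+Z_2\overline{U_*})+\mathcal S\mathcal N(U)$$
therefore has a unique small solution, and $\|U\|\le Ca$. By uniqueness, $U_{(i_1,i_2)}=\overline{U_{(i_2,i_1)}}$.

For $\alpha\in[0,1]$ and $0<t\le1$, substitute $Z_1=\alpha t^{\lambda/\epsilon}$ and $Z_2=\overline{Z_1}$. This gives a real solution of (7.1) and (2.1). The functions $\tilde q,\tilde v,\eta,\zeta$ are $O(a)$ in $C^k$, in the variables $(\log t,\xi)$.

For small $a$, the map $\xi\mapsto\xi+\eta$ is a diffeomorphism onto its image. The front is convex and lies in the neighbourhood where Section 5.1 defined the flow ahead of it. Also $M>1$ along it. We thus obtain solutions with property 2 and the pointwise bounds in property 3, equal to the reference flow for $|x|\ge2\epsilon t$.

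Finally, the displacement of the front, and the deviation of $(\log\rho,u)$ from the reference flow at fixed $x/(\epsilon t)\in\Omega$, are the components of
$$2a\alpha\operatorname{Re}\big(t^{\lambda/\epsilon}U_*\big)+O\big(t^{2\operatorname{Re}\lambda/\epsilon}\big).$$
Along a sequence $t\to0$ the phase of $t^{\lambda/\epsilon}$ can be held at a value for which $\operatorname{Re}(t^{\lambda/\epsilon}U_*)\ne0$. Different values of $\alpha$ therefore give solutions that differ at arbitrarily small times. ∎
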